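\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}

\title{The Return Times Theorem at the $L^1$ Endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain's return times theorem concerns the averages $N^{-1}\sum_{n\le N}f(T^nx)g(S^ny)$ with $f\in L^p$ and $g\in L^q$. It is known to hold for some pairs beyond H\"older duality and to fail for $p=q=1$. We settle the two boundary lines: the theorem fails on $L^1\times L^q$ and on $L^p\times L^1$ for all finite $p$ and $q$. In fact, if one function is only assumed integrable, then no Orlicz condition on the other can replace boundedness. The failure persists on $L(\log L)^a\times L^q$ for $a<1/(2q)$ and on $L^p\times L(\log\log L)^a$ for $a<1/p$.

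We also construct a rank-one transformation on which a nonnegative function produces good weights for $L^1$ if and only if it is bounded.

We give two applications of the method. The double recurrence averages $N^{-1}\sum_{n\le N}f(T^nx)g(T^{2n}x)$ can diverge a.e.\ on $L(\log L)^a\times L(\log L)^b$ whenever $a+b<1$. For independent identically distributed weights and $1<q<\infty$, the return times theorem holds on $L(\log\log L)^a\times L^q$ exactly when $a\ge 1/q$.
\end{abstract}

\maketitle

\section{Introduction}

For operators with enough symmetry, almost everywhere convergence forces a weak-type maximal inequality. This principle is due to Stein \cite{Stein} and Sawyer \cite{Sawyer}. Gao and Grafakos \cite{GG} formulated it for bilinear operators. They applied it to the tail $\sup_n |f(T^nx)g(T^{2n}x)|/n$, which Assani and Buczolich \cite{AB1} had shown to be finite a.e., even for $f\in L^p$, $p>1$, and $g\in L^1$. A tail is the last term of an ergodic average, and it is studied as a test case for that average. Here we examine bilinear averages themselves when one function is merely integrable, and we find that the tail can be misleading. Our main result is Theorem~\ref{main}. One half of it is sharpened in Theorem~\ref{rankone}, and Theorems~\ref{double} and~\ref{iid} are applications.

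Bourgain's return times theorem \cite{B89}, see also \cite{Rudolph,Krause}, states the following. Let $T$ preserve a probability measure on $X$, let $f\in L^p(X)$, and let $1\le p,q\le\infty$ with $1/p+1/q\le1$. Then almost every $x\in X$ has this property: for every probability preserving system $(Y,\nu,S)$ and every $g\in L^q(Y)$, the averages
\begin{equation}\label{rt}
\frac1N\sum_{n=1}^N f(T^nx)\,g(S^ny)
\end{equation}
converge for almost every $y$. The point is that $Y$ and $g$ may be chosen after $x$. For a fixed pair $f,g\in L^1$, convergence for almost every $(x,y)$ is Birkhoff's theorem on $X\times Y$.

The condition $1/p+1/q\le 1$ is not necessary. Assani \cite{A98} replaced it by $p,q>1$ for independent symmetric weights. For general systems, Demeter, Lacey, Tao and Thiele \cite{DLTT} proved the theorem for $p>1$ and $q\ge2$, and Demeter \cite{Demeter} proved it for $p,q>1$ with $1/p+1/q<3/2$. On the other hand, Assani, Buczolich and Mauldin \cite{ABM} showed that it fails for $p=q=1$, because the tail $f(T^nx)g(S^ny)/n$ can be unbounded; see also \cite{DQ} and the survey \cite{AP}.

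To our knowledge, no point of the segments $q=1<p<\infty$ and $p=1<q<\infty$ had been decided. The tail gives no obstruction on either one. On the first it tends to zero by a theorem of Assani \cite{A97}. On the second it does so because $\sum_n|f(T^nx)/n|^q<\infty$ a.e.\ when $f\in L^1$. We show that the averages nevertheless diverge on both segments.

We now fix the terminology. A \emph{system} is an invertible ergodic measure-preserving transformation of a non-atomic standard probability space. A \emph{gauge} is a continuous nondecreasing function $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$ and $\Phi(t)\ge t$ for $t\ge1$. We write $\Phi(L)$ for the class of $f$ with $\int\Phi(|f|)<\infty$. For $a\ge0$, the classes $L(\log L)^a$ and $L(\log\log L)^a$ correspond to the gauges $t\log^a(e+t)$ and $t(\log\log(e^e+t))^a$.

\begin{definition}
For a sequence $w=(w_n)_{n\ge1}$ in $[0,\infty)$ and a system $(Y,\nu,S)$, put
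\[
A_N^wg(y)=\frac1N\sum_{n=1}^Nw_n\,g(S^ny).
\]
\begin{itemize}
\item The sequence $w$ is \emph{good for $L^q$} if $A_N^wg$ converges a.e.\ for every system $Y$ and every $g\in L^q(Y)$.
\item It is \emph{bad for $\Psi(L)$} if every system $Y$ carries a function $0\le g\in\Psi(L)$ with $\limsup_N A_N^wg=\infty$ a.e.
\item The return times theorem \emph{fails on $\Phi(L)\times\Psi(L)$} if every system $(X,\mu,T)$ carries a function $0\le f\in\Phi(L)$ such that $(f(T^nx))_{n\ge1}$ is bad for $\Psi(L)$ for almost every $x$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $1\le p,q<\infty$, and let $\Phi$ and $\Psi$ be arbitrary gauges. The return times theorem fails
\begin{enumerate}
\item[(i)] on $L^1\times\Psi(L)$, and on $L(\log L)^a\times L^q$ for $0\le a<1/(2q)$;
\item[(ii)] on $\Phi(L)\times L^1$, and on $L^p\times L(\log\log L)^a$ for $0\le a<1/p$.
\end{enumerate}
\end{theorem}

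Together with Bourgain's theorem, this shows that \emph{when one of the two exponents equals $1$, the return times theorem holds if and only if the other equals $\infty$}. Even exponential integrability of the other function is not enough.

The proof uses the freedom to choose $g$ after $x$ in order to make the averages \eqref{rt} behave like the distributions of a random walk with a drift. After $D$ steps such a walk has moved by about $D$ but has spread by only about $\sqrt D$, so a small set is seen from every starting point at some time. This mechanism is familiar from moving averages and convolution powers; see Bellow, Jones and Rosenblatt \cite{BJR1,BJR2}. The new point is to produce the drift from a stationary weight, at almost every base point. On the line $p=1$ we choose the sign of each step according to $x$. On the line $q=1$ we wait for a long run of steps in the same direction, and we let $g$ freeze all the earlier steps.

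Section~\ref{ext} gives a single system in which every unbounded $f\ge0$ is a counterexample. Sections~\ref{dr} and~\ref{ind} contain the applications. We do not know whether the exponents $1/(2q)$ and $1/p$ in Theorem~\ref{main} are optimal. We also do not settle the boundary lines for double recurrence, where our result concerns a logarithmic neighborhood of $L^1\times L^1$.

\medskip
{\bf Notation:} We write $\T=\mathbb R/\mathbb Z$, and $\|t\|$ is the distance from $t$ to the nearest integer. Compact groups carry their Haar probability measure $|\cdot|$. For $0<\delta\le1/2$ we set
\[
\phi_\delta(t)=\delta^{-1}\big(1-\|t\|/\delta\big)_+ .
\]
This is an even continuous probability density on $\T$, bounded by $1/\delta$ and supported in $\|t\|\le\delta$. The inequality $A\lesssim B$ means $A\le CB$, where $C$ depends at most on the fixed exponents.

\section{Some preliminary results}

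All our examples except the one in Section~\ref{ind} and the weights in Section~\ref{ext} are built on group rotations. The first lemma, a standard consequence of Rokhlin's lemma, copies a finite piece of a rotation into any system.

\begin{lemma}\label{copy}
Let $(X,\mu,T)$ be a system, let $Z$ be a compact metrizable abelian group, and let $\alpha\in Z$, $N\ge1$ and $\varepsilon>0$. There is a measure-preserving map $\pi:X\to Z$ such that
\[
\pi(T^nx)=\pi(x)+n\alpha\qquad(0\le n\le N)
\]
for all $x$ outside a set of measure at most $\varepsilon$.
\end{lemma}

\begin{proof}
Take a Rokhlin tower $B,TB,\dots,T^{H-1}B$ of height $H>2N/\varepsilon$ whose complement $C$ has measure at most $\varepsilon/2$. With normalized measure, $B$ is a non-atomic standard probability space, so there is a measure-preserving map $\pi_0:B\to Z$. Put $\pi(T^ix)=\pi_0(x)+i\alpha$ for $x\in B$ and $0\le i<H$. If $\mu(C)>0$, let $\pi$ on $C$ be any map sending normalized measure to Haar measure. Then $\pi$ is measure-preserving, and the identity holds outside $C$ and the top $N$ levels.
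\end{proof}

\begin{definition}
Let $0<\eta<1$. A \emph{$(\Psi,\eta)$-test of length $N$} for a nonnegative sequence $w$ consists of a compact metrizable abelian group $W$, an element $\beta\in W$, and a bounded Borel function $G\ge0$ on $W$, such that $\int_W\Psi(G)\le\eta$ and
\[
\max_{m\le N}\frac1m\sum_{n=1}^mw_n\,G(y+n\beta)\ge\frac1\eta
\]
for all $y$ outside a set of measure at most $\eta$.
\end{definition}

A test involves only $w_1,\dots,w_N$. It remains a test if these numbers, or $\eta$, are increased.

\begin{lemma}\label{tests}
\textup{(a)} If $w$ admits a $(\Psi,\eta)$-test for arbitrarily small $\eta$, then $w$ is bad for $\Psi(L)$.

\textup{(b)} Suppose that for every $0<\eta<1$ there are a torus $Z$, a point $\alpha\in Z$, an integer $N$, and a continuous function $F\ge0$ with $\int_Z\Phi(F)\le\eta$, such that $(F(z+n\alpha))_{n\ge1}$ admits a $(\Psi,\eta)$-test of length $N$ for all $z$ outside a set of measure at most $\eta$. Then the return times theorem fails on $\Phi(L)\times\Psi(L)$.
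\end{lemma}

\begin{proof}
(a) Let $Y$ be a system. For each $j\ge1$ take a $(\Psi,2^{-j})$-test $(W_j,\beta_j,G_j)$ of length $N_j$. Let $\pi_j:Y\to W_j$ be given by Lemma~\ref{copy} with $N=N_j$ and $\varepsilon=2^{-j}$, and set $g=\sup_jG_j\circ\pi_j$. Then
\[
\int\Psi(g)\le\sum_j\int\Psi(G_j)\le1,
\]
and in particular $g$ is finite a.e. Outside a set of measure $2^{1-j}$ we have $\sup_NA_N^wg\ge2^j$. Hence $\sup_NA_N^wg=\infty$ a.e. Each $A_N^wg$ is finite a.e., so the upper limit is infinite as well.

(b) Let $X$ be a system. Take $Z_j,\alpha_j,N_j,F_j$ corresponding to $\eta=2^{-j}$, and take $\pi_j:X\to Z_j$ from Lemma~\ref{copy} with $N=N_j$ and $\varepsilon=2^{-j}$. As before, $f=\sup_jF_j\circ\pi_j$ belongs to $\Phi(L)$. For $x$ outside a set of measure $2^{1-j}$, we have $f(T^nx)\ge F_j(\pi_j(x)+n\alpha_j)$ for $n\le N_j$, and the latter sequence admits a $(\Psi,2^{-j})$-test of length $N_j$. By the Borel--Cantelli lemma, for almost every $x$ this holds for all large $j$. Now apply (a).
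\end{proof}

The next lemma provides a rotation that equidistributes its coordinates one after another. For a torus $Z=\T^d$ with ordered coordinates, let $Z_{[k]}$ be the subgroup on which all coordinates after the $k$th vanish.

\begin{lemma}\label{scales}
Let $\mathcal F$ be a compact subset of $C(Z)$, where $Z=\T^d$. There are $\alpha\in Z$ and positive integers $N_1,\dots,N_d$ such that
\[
\Big|\frac1{N_k}\sum_{n=1}^{N_k}H(n\alpha)-\int_{Z_{[k]}}H\Big|\le\frac14\qquad(H\in\mathcal F,\ 1\le k\le d).
\]
\end{lemma}

\begin{proof}
By equicontinuity there is $\delta>0$ such that every $H\in\mathcal F$ changes by at most $1/8$ when each coordinate changes by at most $\delta$. We choose $\alpha_1,N_1,\alpha_2,N_2,\dots$ in this order. Pick $\alpha_k>0$ so that $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$ and $N_j\alpha_k\le\delta$ for all $j<k$. By Weyl's theorem, the averages of $H(n\alpha_1,\dots,n\alpha_k,0,\dots,0)$ tend to $\int_{Z_{[k]}}H$. The convergence is uniform on $\mathcal F$, by compactness. Pick $N_k$ so that the error is at most $1/8$. For $n\le N_k$, the coordinates of $n\alpha$ after the $k$th are at most $\delta$, and they contribute a further error of at most $1/8$.
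\end{proof}

\section{The proof of Theorem~\ref{main}}

We construct one finite model for each boundary line. In the first, the weight is tall and the second function has small support.

\begin{proposition}\label{A}
Let $D\ge200$ be an integer. There exist a torus $Z$, a point $\alpha\in Z$, an integer $N$, and continuous functions $F:Z\to[0,D^D]$ and $G:\T\to[0,1]$ with
\[
\int_ZF=1,\qquad |\{G\ne0\}|\le14/\sqrt D,
\]
which have the following property. For every $z$ outside a set of measure at most $30/D$, there is $\beta\in\T$ such that
\[
\max_{m\le N}\frac1m\sum_{n=1}^mF(z+n\alpha)\,G(y+n\beta)\ge\frac12\qquad\text{for all }y\in\T.
\]
\end{proposition}

\begin{proof}
Let $Z=\T^{2D}$, with coordinates ordered as $z=(v_1,\dots,v_D,u_1,\dots,u_D)$. Define
\[
h(u)=\frac2D\cos(2\pi u),\qquad F(z)=\prod_{j=1}^D\phi_{1/D}\big(v_j-h(u_j)\big).
\]
Then $0\le F\le D^D$, and integration in the $v_j$ gives $\int F=1$. Let $G$ be continuous with values in $[0,1]$, equal to $1$ for $\|y\|\le6/\sqrt D$ and to $0$ for $\|y\|\ge7/\sqrt D$.

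For $\sigma\in\{-1,1\}^D$ let $\chi_\sigma:Z\to\T$ be the homomorphism $\chi_\sigma(z)=\sum_j\sigma_jv_j$. The functions
\[
t\mapsto F(z+t)\,G\big(y+\chi_\sigma(t)\big),\qquad z\in Z,\ y\in\T,\ \sigma\in\{-1,1\}^D,
\]
form a compact family. Apply Lemma~\ref{scales} to it, and let $N$ be the largest of the resulting times.

Fix $z$. Choose $\sigma$ so that $\sigma_jh(u_j)=|h(u_j)|$ for all $j$, and put $\beta=\chi_\sigma(\alpha)$. For $0\le k\le D$ and $y\in\T$, some average of length at most $N$ is within $1/4$ of
\[
I_k(y)=\int_{Z_{[D+k]}}F(z+t)\,G\big(y+\chi_\sigma(t)\big)\,dt .
\]
Write $t=(t_1,\dots,t_D,s_1,\dots,s_D)$, where $s_j=0$ for $j>k$. For fixed $s$, the function $F(z+t)$ is the joint density of the variables
\[
t_j=h(u_j+s_j)-v_j+e_j,
\]
where the $e_j\in[-1/D,1/D]$ are independent with density $\phi_{1/D}$. Taking $s_1,\dots,s_k$ uniform and independent of each other and of the $e_j$, we obtain
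\begin{equation}\label{drift}
I_k(y)=\E\,G\big(y-\chi_\sigma(z)+d_k+\Xi_k\big),
\end{equation}
where
\[
d_k=\sum_{j>k}|h(u_j)|,\qquad \Xi_k=\sum_{j\le k}\sigma_jh(u_j+s_j)+\sum_{j\le D}\sigma_je_j .
\]
The real random variable $\Xi_k$ has mean zero and variance at most $2k/D^2+1/D\le3/D$. Hence $|\Xi_k|\le4/\sqrt D$ with probability at least $13/16$.

The numbers $d_k$ decrease from $d_0$ to $d_D=0$ in steps of size at most $2/D$. As a function of $z$, the quantity $d_0$ has mean $4/\pi$ and variance at most $2/D$. By Chebyshev's inequality, $d_0\ge1$ outside a set of measure at most $2D^{-1}(4/\pi-1)^{-2}\le30/D$.

Suppose that $d_0\ge1$. Then for every $y$ there is $k$ with $\|y-\chi_\sigma(z)+d_k\|\le2/D$. Since $2/D+4/\sqrt D\le6/\sqrt D$, formula \eqref{drift} gives $I_k(y)\ge13/16$. The corresponding average is at least $9/16$.
\end{proof}

In the second model the roles are reversed.

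\begin{proposition}\label{B}
Let $M\ge7$ be an integer. There exist a torus $Z$, a point $\alpha\in Z$, an integer $N$, and a continuous function $F:Z\to[0,1]$ with $|\{F\ne0\}|\le6/M$, which have the following property. For every $z$ outside a set of measure at most $e^{-M}$, there is a continuous function $G\ge0$ on $Z$ with
\[
\int_ZG=1,\qquad\log\log\big(e^e+\|G\|_\infty\big)\lesssim M\log M,
\]
such that
\[
\max_{m\le N}\frac1m\sum_{n=1}^mF(z+n\alpha)\,G(y+n\alpha)\ge\frac12\qquad\text{for all }y\in Z.
\]
\end{proposition}

\begin{proof}
Let $I\subset\T$ be an arc of length $1/(8M)$. Let $h:\T\to[0,1/M]$ equal $1/M$ on $I$, decrease linearly to zero on the two adjacent arcs of length $1/(16M)$, and vanish elsewhere. Thus $h$ has Lipschitz constant $16$, and its support has measure $1/(4M)$. Let $\psi:\T\to[0,1]$ be continuous, equal to $1$ for $\|t\|\le2/M$ and to $0$ for $\|t\|\ge3/M$. Put
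\[
d=M^2(8M)^M,\qquad\delta=\frac1{16M(d+1)} .
\]
On $Z=\T^{d+1}$, with $z=(u_0,\dots,u_d)$ and $y=(y_0,\dots,y_d)$, define
\[
F(z)=\psi\Big(u_0+\sum_{j=1}^dh(u_j)\Big),\qquad G_\ell(y)=\prod_{j=0}^\ell\phi_\delta(y_j)\quad(0\le\ell\le d).
\]
Integration in $u_0$ gives $|\{F\ne0\}|\le6/M$. Each $G_\ell$ has integral $1$ and is bounded by $\delta^{-(d+1)}$, so it has the size required in the statement. Apply Lemma~\ref{scales} to the compact family of functions $t\mapsto F(z+t)G_\ell(y+t)$, and let $N$ be the largest of the resulting times.

Split $\{1,\dots,d\}$ into $M(8M)^M$ blocks of $M$ consecutive indices. For a given block, the probability that all its coordinates $u_j$ lie in $I$ is $(8M)^{-M}$. These events are independent. So, for $z$ outside a set of measure at most $e^{-M}$, there is $0\le\ell\le d-M$ with
\begin{equation}\label{run}
h(u_{\ell+1})=\dots=h(u_{\ell+M})=1/M .
\end{equation}
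Fix such $z$ and $\ell$, and take $G=G_\ell$. Given $y\in Z$, set
\[
\theta=u_0-y_0+\sum_{j=1}^\ell h(u_j-y_j)+\sum_{j=\ell+1}^dh(u_j)\in\T,
\]
and choose $1\le k\le M$ with $\|\theta-k/M\|\le1/M$.

Consider the integral of $F(z+t)G_\ell(y+t)$ over the subgroup in which $t_0,\dots,t_{\ell+k}$ vary. It equals $\E F(z+t)$, where the coordinates of $t$ are independent and
\begin{itemize}
\item $t_j=e_j-y_j$ for $j\le\ell$, with $e_j$ of density $\phi_\delta$;
\item $t_j$ is uniform for $\ell<j\le\ell+k$;
\item $t_j=0$ for $j>\ell+k$.
\end{itemize}
With probability at least $1-k/(4M)\ge3/4$, we have $h(u_j+t_j)=0$ for all $\ell<j\le\ell+k$. On this event, \eqref{run} and the Lipschitz bound show that the argument of $\psi$ in $F(z+t)$ is within $16(\ell+1)\delta\le1/M$ of $\theta-k/M$. Hence $F(z+t)=1$ there. The integral is therefore at least $3/4$, and the corresponding average is at least $1/2$.
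\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $0<\eta<1$. We verify the hypothesis of Lemma~\ref{tests}(b) with the weight $sF$ and the test function $s'G$, where $F$ and $G$ come from one of the two propositions. The exceptional set of $z$ has measure at most $\eta$ once $D$ or $M$ is large. It remains to arrange that $ss'\ge2/\eta$ and that the two gauge integrals are at most $\eta$.

For (i) we use Proposition~\ref{A}. In the case of $L^1\times\Psi(L)$, take $s=\eta$ and $s'=2\eta^{-2}$. Then $\int sF=\eta$, and $\int\Psi(s'G)\le14\Psi(s')/\sqrt D\le\eta$ for large $D$. In the case of $L(\log L)^a\times L^q$, choose $a<\gamma<\gamma'<1/(2q)$ and take $s=D^{-\gamma}$ and $s'=D^{\gamma'}$. As $D\to\infty$ we have $ss'\to\infty$, while
\[
\int sF\log^a(e+sF)\lesssim D^{-\gamma}(D\log D)^a\to0,\qquad\int(s'G)^q\le14D^{q\gamma'-1/2}\to0 .
\]

For (ii) we use Proposition~\ref{B}. In the case of $\Phi(L)\times L^1$, take $s=2\eta^{-2}$ and $s'=\eta$. Then $\int s'G=\eta$, and $\int\Phi(sF)\le6\Phi(s)/M\le\eta$ for large $M$. In the case of $L^p\times L(\log\log L)^a$, choose $a<\gamma<\gamma'<1/p$ and take $s=M^{\gamma'}$ and $s'=M^{-\gamma}$. As $M\to\infty$ we have $ss'\to\infty$, while
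\[
\int(sF)^p\le6M^{p\gamma'-1}\to0,\qquad\int s'G\big(\log\log(e^e+s'G)\big)^a\lesssim M^{-\gamma}(M\log M)^a\to0 .
\]
The last bound is uniform in $z$. This completes the proof.
\end{proof}

\section{The Extension to All Unbounded Weights}\label{ext}

In Theorem~\ref{main} the function $f$ is designed for the purpose. On the line $q=1$ we can instead design the transformation, and then convergence becomes equivalent to the boundedness of $f$.

\begin{theorem}\label{rankone}
There is a rank-one system $(X,\mu,T)$ with the following property. Let $0\le f\in L^1(X)$. If $f\in L^\infty(X)$, then $(f(T^nx))_{n\ge1}$ is good for $L^1$ for almost every $x$. Otherwise it is bad for $L^1$ for almost every $x$.
\end{theorem}

We construct $T$ by cutting and stacking. Fix positive integers $M_j\le j$ such that every positive integer occurs infinitely often in the sequence $(M_j)$. Put $\ell(0)=0$, and $\ell(i)=k$ for $2^{k-1}\le i<2^k$.

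Start with a tower $\mathcal T_1$ of height $h_1=1$. Given the tower $\mathcal T_j$, with levels numbered $0,\dots,h_j-1$, cut it into columns of equal width, numbered by $0\le i<2^{M_j}$. Add $\ell(i)$ new levels below column $i$ and $M_j-\ell(i)$ new levels above it. All columns now have height $P_j=h_j+M_j$. Stack them in increasing order of $i$ to form $\mathcal T_{j+1}$. Thus
\begin{equation}\label{levels}
\text{level }iP_j+\ell(i)+v\text{ of }\mathcal T_{j+1}\text{ lies in level }v\text{ of }\mathcal T_j\qquad(0\le v<h_j).
\end{equation}

Since $h_j\ge2^{j-1}$, we have $\sum M_j/h_j<\infty$. The total measure is therefore finite, and we normalize it to be $1$. We use two standard facts about rank-one constructions \cite{Ferenczi}. The map $T$ is ergodic, and for every measurable set $U$ there are unions $U_j$ of levels of $\mathcal T_j$ with $\mu(U\triangle U_j)\to0$.

\begin{lemma}\label{progressions}
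Let $\mu(U)>0$ and $0<\eta<1$. For almost every $x$ there are integers $P$ and $N$ such that
\[
\max_{m\le N}\frac Pm\,\#\{1\le n\le m:\ n\equiv r\ (\mathrm{mod}\ P),\ T^nx\in U\}\ge\frac12
\]
for all but at most $\eta P$ residue classes $r$ modulo $P$.
\end{lemma}

\begin{proof}
By ergodicity, fix $M$ with $\mu\big(\bigcup_{k=1}^MT^kU\big)>1-\eta/4$. Choose an infinite set $J$ of indices such that $M_j=M$ for $j\in J$ and $\sum_{j\in J}\mu(U\triangle U_j)<\infty$.

Let $V_j$ be the set of indices of the levels that make up $U_j$, and put
\[
V_j'=\bigcup_{k=1}^M(V_j+k)\subset\{0,\dots,P_j-1\}.
\]
Each level has measure at most $1/h_j$. Treating the top $M$ levels separately, we get $\mu\big(\bigcup_{k=1}^MT^kU_j\big)\le(\#V_j'+M^2)/h_j$. Since $P_j/h_j\to1$, it follows that
\begin{equation}\label{many}
\#V_j'\ge(1-\eta/2)P_j\qquad\text{for all large }j\in J.
\end{equation}

Next, define
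\[
E_j(x)=\frac1{P_j}\sum_{n=1}^{2^MP_j}\mathbf 1_{U\triangle U_j}(T^nx).
\]
Then $\sum_{j\in J}\int E_j<\infty$, so $E_j(x)\to0$ along $J$ for almost every $x$. Let $C_j$ be column $0$ of $\mathcal T_j$. Conditionally on any fixed tower $\mathcal T_{j_0}$, the events $C_j$ with $j\in J$ and $j\ge j_0$ are independent and have probability $2^{-M}$. The towers exhaust $X$, so almost every $x$ lies in infinitely many of these $C_j$.

For almost every $x$ we can therefore pick $j\in J$ such that $x\in C_j$, $E_j(x)\le\eta/2$, and \eqref{many} holds. Put $P=P_j$ and $N=2^MP$. The point $x$ lies in some level $u<h_j$ of $\mathcal T_{j+1}$.

Let $v\in V_j'$, say $v-k\in V_j$ with $1\le k\le M$. By \eqref{levels},
\[
T^nx\in U_j\qquad\text{for }n=iP+v-u,\quad 2^{k-1}\le i<2^k .
\]
These are $2^{k-1}$ integers in $[1,2^kP]$, all congruent to $v-u$ modulo $P$. At most $E_j(x)P\le\eta P/2$ residue classes contain an integer $1\le n\le N$ with $T^nx\in U\triangle U_j$. If the class of $v-u$ is not one of them, the required inequality holds with $m=2^kP$. By \eqref{many}, this covers all but at most $\eta P$ classes.
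\end{proof}

\begin{proof}[Proof of Theorem~\ref{rankone}]
The bounded case is Bourgain's theorem with $p=\infty$ and $q=1$. If $f$ is not essentially bounded, apply Lemma~\ref{progressions} to $U=\{f\ge2\eta^{-2}\}$. For almost every $x$, the group $W=\mathbb Z/P\mathbb Z$, the element $\beta=1$, and the function $G=\eta P\,\mathbf 1_{\{0\}}$ form a $(\Psi,\eta)$-test for $(f(T^nx))$, with $\Psi(t)=t$. Let $\eta\to0$ along a sequence and apply Lemma~\ref{tests}(a).
\end{proof}

\section{An application concerning double recurrence}\label{dr}

We turn to the averages whose tail is studied in \cite{AB1,GG}, namely
\[
B_N(f,g)(x)=\frac1N\sum_{n=1}^Nf(T^nx)\,g(T^{2n}x).
\]
Bourgain \cite{B90} proved that they converge a.e.\ for bounded $f$ and $g$. Lacey's maximal inequality \cite{Lacey} extends this to $L^p\times L^q$ for $p,q>1$ with $1/p+1/q<3/2$. Assani and Buczolich \cite{AB2} proved divergence on $L^1\times L^1$ by showing that the tail can be unbounded. Recently Alves and Grafakos \cite{AG} showed that the bilinear maximal function on the line is not of restricted weak type $(1,1,1/2)$. Lemma~\ref{scales} gives a short proof of divergence in considerably smaller spaces.

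\begin{theorem}\label{double}
Let $a,b\ge0$ and $a+b<1$. Every system carries nonnegative functions $f\in L(\log L)^a$ and $g\in L(\log L)^b$ such that $\limsup_NB_N(f,g)=\infty$ almost everywhere.
\end{theorem}

Here $g$ cannot depend on $x$, so we do not use a drift. Instead we build a pair of functions whose average has a high peak at one intermediate scale and is constant at the finer and coarser scales. We then take a tensor power. The result is reminiscent of Burkholder's theorem that two successive martingale limits require $L\log L$ \cite{Burkholder}.

\begin{proposition}\label{C}
There is $c>0$ such that the following holds for all large $\Lambda$. There exist a torus $Z$, a point $\alpha\in Z$, an integer $N$, and continuous functions $F,G\ge0$ on $Z$ with
\[
\int F=\int G=1,\qquad\log\|F\|_\infty+\log\|G\|_\infty\lesssim\Lambda\log^2\Lambda,
\]
such that
\[
\max_{m\le N}\frac1m\sum_{n=1}^mF(z+n\alpha)\,G(z+2n\alpha)\ge c\Lambda
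\]
for all $z$ outside a set of measure at most $1/\Lambda$.
\end{proposition}

\begin{proof}
Let $\phi=\phi_{1/\Lambda}$. Fix nonzero continuous functions $\kappa_1,\kappa_2:\T\to[0,1]$ with disjoint supports. For $\zeta=(v,u,w)\in\T^3$ put
\[
F_0(\zeta)=1+\kappa_1(u)\big(\phi(v)-1\big),\qquad G_0(\zeta)=1+\kappa_2(u)\big(\phi(v+w)-1\big).
\]
These functions take values in $[0,\Lambda]$ and have integral $1$. Define
\[
\Gamma(s)=\int_\T\phi(t)\phi(s+2t)\,dt,\qquad\rho(u)=\int_\T\kappa_1(u+t)\kappa_2(u+2t)\,dt .
\]
Then $\int\Gamma=1$, and for $t=(t_1,t_2,t_3)$ we have
\begin{equation}\label{block}
\int_\T F_0(\zeta+t)G_0(\zeta+2t)\,dt_1=1+\kappa_1(u+t_2)\kappa_2(u+2t_2)\big(\Gamma(w-v+2t_3)-1\big).
\end{equation}

For $i=1,2,3$, let $Q_i(\zeta)$ be the integral of $F_0(\zeta+t)G_0(\zeta+2t)$ over the subgroup in which the first $i$ coordinates of $t$ vary. From \eqref{block}, $\kappa_1\kappa_2=0$ and $\int\Gamma=1$, we obtain
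\[
Q_1=1,\qquad Q_2(\zeta)=1+\rho(u)\big(\Gamma(w-v)-1\big),\qquad Q_3=1 .
\]
Since $0\le\rho\le1$, we have $Q_2(\zeta)\ge\rho(u)\Gamma(w-v)$. The function $\rho$ does not depend on $\Lambda$, and $\int\rho=\int\kappa_1\int\kappa_2>0$. If $\|s\|\le1/(4\Lambda)$, then restricting the integral to $\|t\|\le1/(8\Lambda)$ gives $\Gamma(s)\ge\Lambda/16$. Hence there is an absolute constant $c>0$ such that
\begin{equation}\label{peak}
|\{Q_2\ge2c\Lambda\}|\ge c/\Lambda .
\end{equation}

Let $D=\lceil c^{-1}\Lambda\log\Lambda\rceil$ and $Z=(\T^3)^D$. For $z=(\zeta_1,\dots,\zeta_D)$ with $\zeta_j=(v_j,u_j,w_j)$, set
\[
F(z)=\prod_{j=1}^DF_0(\zeta_j),\qquad G(z)=\prod_{j=1}^DG_0(\zeta_j).
\]
Both functions have integral $1$ and are bounded by $\Lambda^D$. Order the coordinates as
\[
v_1,\dots,v_D,\ u_1,w_1,\ u_2,w_2,\ \dots,\ u_D,w_D ,
\]
and apply Lemma~\ref{scales} to the family of functions $t\mapsto F(z+t)G(z+2t)$, $z\in Z$. Let $N$ be the largest of the resulting times. The integral over the subgroup whose last free coordinate is $u_k$ equals
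\[
\prod_{j<k}Q_3(\zeta_j)\cdot Q_2(\zeta_k)\cdot\prod_{j>k}Q_1(\zeta_j)=Q_2(\zeta_k).
\]
By \eqref{peak} and independence, $\max_kQ_2(\zeta_k)\ge2c\Lambda$ outside a set of measure at most $(1-c/\Lambda)^D\le1/\Lambda$. For such $z$, one of the averages is at least $2c\Lambda-1/4$, which exceeds $c\Lambda$ for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{double}]
Choose $\gamma>a$ and $\gamma'>b$ with $\gamma+\gamma'<1$. For all large $j$, take $Z_j,\alpha_j,N_j,F_j,G_j$ from Proposition~\ref{C} with $\Lambda=2^j$. Let $\pi_j:X\to Z_j$ be given by Lemma~\ref{copy} with $N=2N_j$ and $\varepsilon=2^{-j}$. Define
\[
f=\sup_j2^{-\gamma j}F_j\circ\pi_j,\qquad g=\sup_j2^{-\gamma'j}G_j\circ\pi_j .
\]
Then
\[
\int f\log^a(e+f)\lesssim\sum_j2^{-\gamma j}(2^jj^2)^a<\infty,
\]
and likewise $g\in L(\log L)^b$. Outside a set of measure $2^{1-j}$ we have $\sup_NB_N(f,g)\ge c\,2^{(1-\gamma-\gamma')j}$. So the supremum is infinite a.e. Each $B_N(f,g)$ is finite a.e., and the theorem follows.
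\end{proof}

The $L^q$ norms of the functions in Proposition~\ref{C} grow exponentially in $\Lambda$ for every $q>1$. The construction therefore does not decide whether $B_N(f,g)$ converges a.e.\ on $L^1\times L^q$ for $1<q<\infty$.

\section{An application concerning independent weights}\label{ind}

For independent weights we can locate the threshold on the line $p=1$ exactly in the scale $L(\log\log L)^a$. This sharpens the moment condition in Assani's theorem \cite{A98}. It also shows that the logarithmic examples of Theorem~\ref{main}(i) with $a>0$ and $q>1$ cannot be independent sequences.

\begin{theorem}\label{iid}
Let $1<q<\infty$.
\begin{enumerate}
\item[(i)] If $w_1,w_2,\dots$ are independent, identically distributed and nonnegative, and $w_1\in L(\log\log L)^{1/q}$, then almost surely $w$ is good for $L^q$.
\item[(ii)] For every $0\le a<1/q$ there is such a sequence with $w_1\in L(\log\log L)^a$ that is almost surely bad for $L^q$.
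\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Bourgain's theorem with $p=1$, almost surely $A_N^wg$ converges a.e.\ for every system and every bounded $g$. By density and positivity, it suffices to show that almost surely $g\mapsto\sup_{j\ge1}A^w_{2^j}|g|$ is bounded on $L^q(Y)$ for every $Y$.

For $k\ge1$, let $\xi_{k,n}$ be the indicator of the event $2^{k-1}<w_n\le2^k$. Put $p_k=\E\,\xi_{k,n}$ and $m_k=2^kp_k$. The hypothesis gives
\begin{equation}\label{moment}
\sum_km_k\log^{1/q}(k+1)<\infty .
\end{equation}
Almost surely $w_n\le n$ for all but finitely many $n$, and the exceptional terms contribute a bounded operator. For the remaining $n\le2^j$ we have $w_n\le1+\sum_{k\le j}2^k\xi_{k,n}$. The constant $1$ is handled by the maximal ergodic theorem. So we must bound $\sup_j\sum_{k\le j}K_{k,j}|g|$, where
\[
K_{k,j}g=2^{k-j}\sum_{n=1}^{2^j}\xi_{k,n}\,g\circ S^n .
\]
Call the pair $(k,j)$ \emph{near} if $k\le j\le k+L\log(k+1)$, and \emph{far} if $j$ is larger. The constant $L=L(q)$ is chosen below.

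The near pairs contribute an operator of norm at most $(\sum_jR_j^q)^{1/q}$, where
\[
R_j=\s_{k:\,(k,j)\text{ near}}\ 2^{k-j}\sum_{n=1}^{2^j}\xi_{k,n}.
\]
For each $n$ at most one $\xi_{k,n}$ is nonzero. Rosenthal's inequality for nonnegative variables therefore gives
\[
\E R_j^q\lesssim\Big(\sum_{k:\,(k,j)\text{ near}}m_k\Big)^q+\sum_{k\le j}2^{(k-j)(q-1)}m_k .
\]
The first term is summable in $j$ by Minkowski's inequality and \eqref{moment}. The second is summable because $\sum m_k<\infty$. Hence $\sum_jR_j^q<\infty$ almost surely.

For the far pairs, replace $\xi_{k,n}$ by $p_k+(\xi_{k,n}-p_k)$. The terms $p_k$ contribute at most $\sum m_k$ times the ergodic maximal function. On every $Y$, the centered part of $K_{k,j}$ has $L^1$ and $L^\infty$ norms at most $a_{k,j}$ and $L^2$ norm at most $b_{k,j}$, where
\[
a_{k,j}=2^{k-j}\sum_{n=1}^{2^j}|\xi_{k,n}-p_k|,\qquad b_{k,j}=2^{k-j}\sup_{t\in\T}\Big|\sum_{n=1}^{2^j}(\xi_{k,n}-p_k)e^{2\pi int}\Big| .
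\]
We have $\E a_{k,j}\le2m_k\lesssim1$. By symmetrization and the Salem--Zygmund inequality,
\[
\E b_{k,j}\lesssim2^{k-j}(j2^jp_k)^{1/2}\lesssim(j2^{k-j})^{1/2}.
\]
By interpolation, the $L^q$ norm is at most $a_{k,j}^{1-\theta}b_{k,j}^\theta$ with $\theta=2/\max(q,q')$. By H\"older's inequality, this has expectation $\lesssim(j2^{k-j})^{\theta/2}$. If $L$ is large, the sum of these bounds over $j>k+L\log(k+1)$ is $\lesssim k^{-2}$. So the sum of the norms over all far pairs is finite almost surely, uniformly in $Y$. This proves (i).

\medskip
(ii) Choose $a<\gamma<\gamma'<1/q$. For $M=2,4,8,\dots$ put
\[
R=4^M,\qquad H=RM^2,\qquad K=M(2H+3)^R,
\]
so that $\log\log K\lesssim M$. For each such $M$, let $w_1$ take the value $M^{-\gamma}K$ with probability $1/K$, and let $w_1=0$ otherwise. Since $\sum_MM^{a-\gamma}<\infty$, we have $w_1\in L(\log\log L)^a$.

Fix $M$, and let $n_1<n_2<\cdots$ be the times at which $w_n=M^{-\gamma}K$. The gaps are independent geometric variables with mean $K$, and each of their values has probability at most $1/K$. With probability at least $1-2^{-M}-1/M$, the following two statements hold.
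\begin{itemize}
\item We have $n_i\le2iK$ for $i=2^{M+k}$, $1\le k\le M$. Indeed, by Chebyshev's inequality each of these fails with probability at most $1/i$.
\item There is no nontrivial integer relation $\sum_{i\le R}c_in_i=0$ with $|c_i|\le H+1$. Indeed, conditioning on the times before the last one that occurs in it, each relation has probability at most $1/K$.
\end{itemize}

Assume both. Put $\tau_i=k/M$ for $2^{M+k-1}<i\le2^{M+k}$ and $1\le k\le M$, and put $\tau_i=0$ for $i\le2^M$. Let $\mathcal K$ be the Fej\'er kernel of degree $H$. By the absence of relations, $\prod_{i\le R}\mathcal K(n_i\beta-\tau_i)$ is a probability density in $\beta\in\T$, and under this density
\[
\sum_{i\le R}\big(1-\cos2\pi(n_i\beta-\tau_i)\big)
\]
has mean $R/(H+1)\le M^{-2}$. Since $1-\cos2\pi t\ge8\|t\|^2$, some $\beta$ satisfies $\|n_i\beta-\tau_i\|\le1/M$ for all $i\le R$.

Let $G(y)=M^{\gamma'}$ for $\|y\|\le2/M$, and let $G(y)=0$ otherwise. Given $y\in\T$, choose $1\le k\le M$ with $\|y+k/M\|\le1/M$. Then $G(y+n_i\beta)=M^{\gamma'}$ for the $2^{M+k-1}$ indices with $2^{M+k-1}<i\le2^{M+k}$. With $m=2^{M+k+1}K$ we obtain
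\[
\frac1m\sum_{n=1}^mw_nG(y+n\beta)\ge\frac14M^{\gamma'-\gamma},\qquad\text{while}\qquad\int G^q\le4M^{q\gamma'-1}.
\]
Almost surely this happens for all large $M$. So $w$ admits $(\Psi,\eta)$-tests with $\Psi(t)=t^q$ and arbitrarily small $\eta$, and Lemma~\ref{tests}(a) completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N. J. Alves and L. Grafakos, \emph{The endpoint behavior of the bilinear Hilbert transform}, arXiv:2611.11401.

\bibitem{A97} I. Assani, \emph{Strong laws for weighted sums of independent identically distributed random variables}, Duke Math. J. \textbf{88} (1997), 217--246.

\bibitem{A98} I. Assani, \emph{A weighted pointwise ergodic theorem}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{34} (1998), 139--150.

\bibitem{AB1} I. Assani and Z. Buczolich, \emph{The $(L^p,L^q)$ bilinear Hardy--Littlewood function for the tail}, Israel J. Math. \textbf{179} (2010), 173--187.

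\bibitem{AB2} I. Assani and Z. Buczolich, \emph{The $(L^1,L^1)$ bilinear Hardy--Littlewood function and Furstenberg averages}, Rev. Mat. Iberoam. \textbf{26} (2010), 861--890.

\bibitem{ABM} I. Assani, Z. Buczolich and R. D. Mauldin, \emph{An $L^1$ counting problem in ergodic theory}, J. Anal. Math. \textbf{95} (2005), 221--241.

\bibitem{AP} I. Assani and K. Presser, \emph{A survey of the return times theorem}, in Ergodic Theory and Dynamical Systems, De Gruyter, Berlin, 2014.

\bibitem{BJR1} A. Bellow, R. Jones and J. Rosenblatt, \emph{Convergence for moving averages}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 43--62.

\bibitem{BJR2} A. Bellow, R. Jones and J. Rosenblatt, \emph{Almost everywhere convergence of convolution powers}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 415--432.

\bibitem{B89} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, with an appendix by the author, H. Furstenberg, Y. Katznelson and D. S. Ornstein, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.

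\bibitem{B90} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. \textbf{404} (1990), 140--161.

\bibitem{Burkholder} D. L. Burkholder, \emph{Successive conditional expectations of an integrable function}, Ann. Math. Statist. \textbf{33} (1962), 887--893.

\bibitem{Demeter} C. Demeter, \emph{Improved range in the return times theorem}, Canad. Math. Bull. \textbf{55} (2012), 708--722.

\bibitem{DLTT} C. Demeter, M. Lacey, T. Tao and C. Thiele, \emph{Breaking the duality in the return times theorem}, Duke Math. J. \textbf{143} (2008), 281--355.

\bibitem{DQ} C. Demeter and A. Quas, \emph{Weak-$L^1$ estimates and ergodic theorems}, New York J. Math. \textbf{10} (2004), 169--174.

\bibitem{Ferenczi} S. Ferenczi, \emph{Systems of finite rank}, Colloq. Math. \textbf{73} (1997), 35--65.

\bibitem{GG} X. Gao and L. Grafakos, \emph{A.e.\ convergence versus boundedness}, arXiv:2602.16654.

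\bibitem{Krause} B. Krause, \emph{A unified approach to two pointwise ergodic theorems: double recurrence and return times}, arXiv:2501.06877.

\bibitem{Lacey} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. \textbf{151} (2000), 35--57.

\bibitem{Rudolph} D. J. Rudolph, \emph{A joinings proof of Bourgain's return time theorem}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 197--203.

\bibitem{Sawyer} S. Sawyer, \emph{Maximal inequalities of weak type}, Ann. of Math. \textbf{84} (1966), 157--174.

\bibitem{Stein} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. \textbf{74} (1961), 140--170.

\end{thebibliography}

\end{document}
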